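\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\hypersetup{linkcolor=black, citecolor=black}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Zb}{\overline{\mathbb{Z}}_p}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
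\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\bkappa}{\boldsymbol{\kappa}}
\newcommand{\eps}{\epsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RU}{\mathrm{U}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\bc}{\mathrm{BC}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Selmer Groups at Non-central Critical Points]{Theta Congruences, Selmer Groups, and Standard $L$-functions of $\GL_N$: Non-central Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard $L$-function of a cohomological cuspidal representation is non-zero at every critical point other than the centre. The Bloch--Kato conjecture therefore predicts that the corresponding Selmer groups vanish. We prove this for polarizable representations of $\GL_N$ over CM fields and of $\GL_{2n}$ over totally real fields, in every rank, and for every prime $p$ at which the Galois representation is strongly irreducible. Nothing is assumed about the residual representation or the local components at $p$.

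Whenever a non-central critical point exists, we deduce the weak Leopoldt conjecture and, under the Panchishkin condition, that the cyclotomic Selmer group is cotorsion. The proof uses no Euler system of cohomology classes. Congruences satisfied by explicit theta lifts give a lower bound for a family of Selmer groups, and a comparison of degrees at trivial zeros turns it into an upper bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a totally real field and let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_{2n}(\BA_k)$ that is of symplectic type and cohomological up to twist. The integral of Friedberg and Jacquet \cite{FJ} expresses the critical values of $L(s,\Pi\otimes\chi)$ as modular symbols. The archimedean factor of these symbols was shown to be non-zero by Sun \cite{Sun}, and by Chen, Jiang, Lin and Tian \cite{CJLT} with explicit test vectors. As a result one now has period relations for the critical values \cite{JST} and $p$-adic $L$-functions interpolating them \cite{AG,DJR}.

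These results concern the analytic side of the conjectures of Bloch--Kato \cite{BK} and Greenberg \cite{Gre}. The arithmetic meaning of the critical values is expected to lie in the Selmer groups of the Galois representation of $\Pi$. There the first two problems are the following.
\begin{enumerate}
\item {\bf Vanishing}: The Selmer group is zero at every non-central critical point, because the $L$-value there is non-zero \cite{JS}.
\item {\bf Cotorsion}: At an ordinary prime $p$, the Selmer group over $k(\mu_{p^\infty})$ is cotorsion. Without this there is no characteristic ideal to compare with the $p$-adic $L$-function.
\end{enumerate}
For $\GL_2$ over $\BQ$ both were solved by Kato \cite{Ka}. His method needs an Euler system with an explicit reciprocity law, and these are available only in a few cases of small rank.

In this paper we solve Problem (1) in all ranks, and Problem (2) whenever there is a non-central critical point, assuming that the Galois representation is strongly irreducible. The argument works for all polarizable representations, so we state it in that generality.

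\subsection{Polarizable representations and critical points}
Let $k$ be a totally real or CM field, with maximal totally real subfield $k^+$ and complex conjugation $c$. Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_N(\BA_k)$ with the following two properties.
\begin{itemize}
\item[(P)] $\Pi^c\simeq\Pi^\vee\otimes(\eta\circ\mathrm{N}_{k/k^+})$ for a Hecke character $\eta$ of $k^+$ of finite order, with $\eta_v(-1)$ independent of $v\mid\infty$.
\item[(R)] For $v\mid\infty$, the Langlands parameter of $\Pi_v$ restricts to $\BC^\times$ as $\bigoplus_{j}(z/\abs{z})^{l_{v,j}}$, with integers $l_{v,1}>\cdots>l_{v,N}$ whose parity is independent of $v$ and $j$.
\end{itemize}
These are the unitary twists of the regular algebraic polarizable cuspidal representations of \cite{BLGGT}. They include the representations of symplectic type considered above, and their twists by characters of finite order. Put
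$$l(\Pi):=\min_{v,j}\abs{l_{v,j}}.$$

Fix a prime $p$ and an isomorphism $\BC\simeq\Qb$, by which we identify the two fields. Write $\Gamma_k$ for the absolute Galois group and $\eps$ for the cyclotomic character. Frobenius elements are geometric. For $s\in\frac12l(\Pi)+\BZ$ there is a semisimple representation $V_s$ of $\Gamma_k$, over a finite extension $E$ of $\BQ_p$, with
$$L(z,V_s)=L(z+s,\Pi).$$
It is de Rham at $p$, pure of weight $-2s$, and compatible with the local Langlands correspondence at all finite places (\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca}). One has $V_{s+1}=V_s(1)$. We call such an $s$ {\sl critical} if
\begin{equation}\label{eq: critical}
\abs{2s-1}<l(\Pi).
\end{equation}
If $k$ is CM or $N$ is even, these are exactly the critical points of Deligne. A critical point $s\neq\frac12$ exists if and only if $l(\Pi)\geq2$.

We call $V_s$ {\sl strongly irreducible} if it is absolutely irreducible on every open subgroup of $\Gamma_k$. This holds for every $p$ if some local component of $\Pi$ is a twist of the Steinberg representation. It also holds for every $p$ if $\Pi$ comes from a non-CM Hilbert modular form or from one of its symmetric powers.

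\subsection{Selmer groups and earlier work}
For a $p$-adic representation $W$ of $\Gamma_k$, let $H^1_f(k,W)$ be the group of classes that are unramified away from $p$ and crystalline at $p$. For irreducible non-trivial $W$, Bloch and Kato predict that its dimension is the order of $L(z,W^*(1))$ at $z=0$.

Beyond \cite{Ka}, Euler systems have given results on Problems (1) and (2), under various hypotheses on $p$, for Hecke characters of imaginary quadratic fields \cite{Ru}, for $\GL_2\times\GL_2$ and $\mathrm{GSp}_4$ over $\BQ$ \cite{KLZ,LZ1}, for Hilbert modular forms over real quadratic fields \cite{LZ2}, and for twists of modular forms over imaginary quadratic fields \cite{BSV}. In arbitrary rank we know of two kinds of vanishing theorems. The first concerns the central point and uses cycles on Shimura varieties \cite{LTXZZ,Pe,Co}. The second concerns adjoint representations and uses the Taylor--Wiles method \cite{NT,Th,AHTW}. Neither applies in general to $V_s$ with $s\neq\frac12$.

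Congruences between automorphic forms give {\sl lower} bounds for Selmer groups, by the method of Ribet and Wiles \cite{Ri,Wi}; see \cite{BC,Wan} for higher rank. The idea of producing such congruences from theta lifts and the Rallis inner product formula is due to Harris, Li and Skinner \cite{HLS}. That congruences in a tame tower can also lead to upper bounds appears in Urban's work on adjoint Euler systems \cite{Ur}.

\subsection{Theta congruences and the vanishing theorem}
Write the critical point as $s=\frac{1-d}{2}$ with $d\geq1$. The proof has three ingredients.
\begin{enumerate}
\item We descend $\Pi$ to a unitary group in $N$ variables, twist it by tamely ramified characters $\chi$ of $p$-power order, and lift it to a definite unitary group in $N+d$ variables. With explicit test vectors, the lifts are $p$-adically bounded and primitive, uniformly in the ramified primes. Their norms form a Stickelberger element $\CL$ built from the values $L(\frac{1+d}2,\Pi\otimes\chi)$.
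\item We let the ramified primes vary so that their Frobenius elements tend to elements acting trivially on $V_s$. In the limit $\CL$ is a power series with trivial zeros. The method of Ribet and Wiles shows that $\CL$ divides a determinant $D$ attached to a Selmer module.
\item The leading form of $D$ is multihomogeneous, and the trivial zeros force the leading form of $\CL$ to have the same multidegree. So the two are proportional. One coefficient is the $L$-value on one side, and on the other side it vanishes unless the Selmer group is zero.
\end{enumerate}
The leading forms in (3) are analogues of those in the refined conjectures of Gross and Mazur--Tate \cite{Gro,MT}. Ribet's method was applied to leading terms at trivial zeros in \cite{DKV}, and $L$-values in tame towers are studied in \cite{KN}. The limit in (2) is taken with an ultrafilter, following \cite{Sch,Pan,NT}.

\begin{thm}[Main Theorem]\label{thm-main}
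Let $\Pi$ satisfy {\rm(P)} and {\rm(R)}, let $p$ be any prime, and let $s\neq\frac12$ be critical. If $V_s$ is strongly irreducible, then
$$H^1_f(k,V_s)=0\qquad\text{and}\qquad H^1_f(k,V_s^*(1))=0.$$
\end{thm}

\begin{cor}\label{cor-main}
Let $\Pi$ satisfy {\rm(P)} and {\rm(R)} with $l(\Pi)\geq2$. Let $s$ be critical, assume that $V_s$ is strongly irreducible, and let $T\subset V_s$ be a stable lattice.
\begin{enumerate}
\item The weak Leopoldt conjecture \cite{PR} holds for $V_s$. That is, for any finite set $S$ containing the places above $p$ and the ramified places, $\varprojlim_jH^2(\Gamma_{k(\mu_{p^j}),S},T)$ is a torsion Iwasawa module.
\item Assume the Panchishkin condition: for each $v\mid p$ there is a $\Gamma_{k_v}$-stable subspace $V_v^+\subset V_s$ such that $D_{\mathrm{dR}}(V_v^+)$ is a complement of $\mathrm{Fil}^0D_{\mathrm{dR}}(V_s)$. Then Greenberg's Selmer group of $V_s/T$ over $k(\mu_{p^\infty})$ is cotorsion.
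\item If in addition $\frac12$ is critical, then $H^1_f(k,V_{1/2}\otimes\kappa)=0$ for all but finitely many characters $\kappa$ of finite order of $\Gal(k(\mu_{p^\infty})/k)$.
\end{enumerate}
\end{cor}

For $N=2$ this covers all non-CM Hilbert newforms whose weights are at least $3$ and of the same parity, over any totally real field. For ordinary $\Pi$ of symplectic type, part (3) is the algebraic counterpart of the theorem of \cite{DJR} that $L(\frac12,\Pi\otimes\kappa)\neq0$ for almost all $\kappa$.

\begin{rk}
We prove nothing about an individual central value, nor about the exact order of Tate--Shafarevich groups. We use the endoscopic classification for unitary groups \cite{Mok,KMSW,CZ} and the theorem of \cite{CLH} as they stand in the literature; these rest on the stabilization of the twisted trace formula.
\end{rk}

Section \ref{sec-prelim} contains reductions and some Galois cohomology. The two main technical parts are the study of the theta lifts in Section \ref{sec-theta} and the construction of extension classes in Section \ref{sec-ext}. The auxiliary primes are chosen in Section \ref{sec-primes}, and the proofs are completed in Section \ref{sec-final}.

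\section{Cohomological Representations and Galois Cohomology}\label{sec-prelim}

This section places $\Pi$ over a convenient CM field and selects the Galois elements that the auxiliary primes will approximate. We enlarge $E$ finitely often without comment, and write $\CO$ for its ring of integers.

\subsection{Some reductions}\label{subsec-red}
Restriction to a finite extension is injective on $H^1_f$. Solvable base changes of $\Pi$ remain cuspidal, because $V_s$ is strongly irreducible. We may therefore replace $k$ by a solvable CM extension $F$ such that:
\begin{itemize}
\item $\Pi^c\simeq\Pi^\vee$, and each non-archimedean $\Pi_w$ has an Iwahori-fixed vector;
\item $F/F^+$ is unramified at all finite places, and it is split at the places above $2p$ and at those where $\Pi$ is ramified.
\end{itemize}
Now $V_s^*(1)\simeq V_{1-s}^c$, so the theorem is symmetric under $s\mapsto1-s$. We assume $s<\frac12$ and put
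$$s=\frac{1-d}2,\qquad s_0=\frac{1+d}2,\qquad m=N+d,\qquad V=V_s .$$
Then $d\geq1$, the weight of $V$ is $d-1$, and $V^c\simeq V^*(1-d)$. By \eqref{eq: critical},
\begin{equation}\label{eq: gap}
\abs{l_{v,j}}\geq d+1,\qquad l_{v,j}\equiv d+1\pmod 2 .
\end{equation}

Let $\psi$ be the standard additive character of $\BA=\BA_{F^+}$. We shall need a skew-Hermitian space $Y$ of dimension $N$ over $F$ with two properties. At $v\mid\infty$, its signature is given by the numbers of positive and negative $l_{v,j}$. At each inert place it has a lattice that is self-dual for $\psi$. These conditions define a space over $\BA_F$, and such a space becomes rational after any quadratic extension of $F^+$, since its discriminant is replaced by its square in the product formula. So $Y$ exists after we replace $F$ by $F(\sqrt\ell)$, for a large prime $\ell\equiv1\pmod4$ that splits completely in $F$.

Fix a unitary Hecke character $\mu$ of $F$ that extends the quadratic character of $F/F^+$ and is unramified at $p$ and at the inert places. Fix a split prime $\fl\nmid p$ of $F$, at which $\Pi$ and $\mu$ are unramified, together with a non-trivial tame character $\eta_0$ of $\CO_\fl^\times$ of order prime to $p$. Finally, fix a finite $c$-stable set $S$ of split primes of $F$ that generates the class group and contains $\fl$, the primes above $p$, and the primes where $\Pi$ or $\mu$ is ramified. We also view $S$ as a set of places of $F^+$.

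\subsection{Definite unitary groups}\label{subsec-def}
Let $X=F^m$ with the standard Hermitian form and let $H=\RU(X)$. By \cite[Corollaire 5.3]{La}, an automorphic representation $\sigma$ of $H(\BA)$ has a base change $\bc(\sigma)$, which is an isobaric sum of conjugate self-dual discrete representations. It is compatible with local base change at the archimedean places, at the split places, and at the inert places where $\sigma$ is spherical. The same holds for the subgroup $H'=\RU(F^N)$ acting on the first $N$ coordinates.

By \cite{BLGGT,Ca} there is a semisimple representation $r_\sigma$ of $\Gamma_F$ that corresponds to $\bc(\sigma)\otimes\mu^{-N}\abs{\cdot}^{(1-d)/2}$ at all finite places. It satisfies $r_\sigma^c\simeq r_\sigma^*(1-d)$. It is semistable at $p$ if $\sigma$ has Iwahori-fixed vectors there. By the classification of the discrete spectrum of the general linear group,
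\begin{equation}\label{eq: shape}
r_\sigma=\bigoplus_i\bigoplus_{a=0}^{d_i-1}\rho_i(-a),\qquad\rho_i\text{ pure of weight }d-d_i .
\end{equation}
For a character $\chi$ of $\Gamma_F$ of finite order we put
$$r_\chi:=(V\otimes\chi)\oplus1\oplus\eps^{-1}\oplus\cdots\oplus\eps^{1-d}.$$
By \eqref{eq: gap}, $r_1$ has distinct Hodge--Tate weights.

\subsection{Galois cohomology}
Put
$$\CS=H^1_f(F,V),\qquad\CS^*=H^1_f(F,V^*(1)).$$

\begin{lemma}\label{lemma: local}
For every finite place $w$ we have $H^0(F_w,V^*(1))=0$. The group $H^1_f(F_w,V)$ equals $H^1(F_w,V)$ if $w\nmid p$, and equals $H^1_g(F_w,V)$ if $w\mid p$. Moreover $\dim\CS=\dim\CS^*$.
\end{lemma}
\begin{proof}
The Weil--Deligne representation of $V^*(1)$ at $w$ is pure of weight $-d-1$. Hence Frobenius has negative weights on the kernel of monodromy, which gives the local statements \cite[\S3]{BK}. Neither $V$ nor $V^*(1)$ has global invariants, so global duality \cite[II.2.2]{FPR} gives
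\begin{equation}\label{eq: euler}
\dim\CS-\dim\CS^*=\sum_{w\mid p}\dim_E\frac{D_{\mathrm{dR},w}(V)}{\mathrm{Fil}^0}-\sum_{w\mid\infty}\dim H^0(F_w,V).
\end{equation}
The Hodge types of $V$ at $v$ are $(\frac{d-1+l_{v,j}}2,\frac{d-1-l_{v,j}}2)$. By \eqref{eq: gap} exactly one entry of each pair is negative. So both sums equal $N[F^+:\BQ]$.
\end{proof}

Let $L$ be the extension of $F$ cut out by $V\oplus\eps$. It is Galois over $F^+$.

\begin{lemma}\label{lemma: elements}
\begin{enumerate}
\item There is $\gamma_0\in\Gamma_F$ such that the $m$ eigenvalues of $r_1(\gamma_0)$ are distinct modulo roots of unity.
\item There is $\gamma'\in\Gamma_{F(\mu_{p^\infty})}$ none of whose eigenvalues on $V$ is a root of unity.
\item For $W=V$, $V^*(1)$ or $E(1)$, the restriction map $H^1(F,W)\to\Hom(\Gamma_L,W)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
By Sen's theorem \cite{Sen}, the Hodge--Tate operator of a representation lies in the $\BC_p$-span of the Lie algebra of its image. So the Lie algebra of $r_1(\Gamma_F)$ has an element with distinct eigenvalues. The exponential of a small multiple of it gives (1).

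Let $\fg\supset\fg_0$ be the Lie algebras of the images of $\Gamma_F$ and $\Gamma_{F(\mu_{p^\infty})}$ in $\GL(V)$. By strong irreducibility, $\fg$ is reductive and its centre consists of scalars. Also $\fg_0\supset[\fg,\fg]$. For (2) it suffices to find an invertible matrix in $\fg_0$. If $\fg_0\neq[\fg,\fg]$, there is a non-zero scalar in $\fg_0$. Otherwise $\det V$ has finite order on $\Gamma_{F(\mu_{p^\infty})}$, which forces $\sum_jl_{v,j}=0$. The traceless part of the Hodge--Tate operator then has the eigenvalues $l_{v,j}/2$ up to sign, and it lies in the span of $[\fg,\fg]$. These eigenvalues are non-zero, so the determinant does not vanish identically on $\fg_0$.

The Lie algebra of $\Gal(L/F)$ is reductive and acts on $W$ semisimply and without invariants. Hence $H^1(\Gal(L/F),W)=0$, which gives (3).
\end{proof}

Fix a generator of $\BZ_p(1)$. Then the natural pairing of $V$ with $V^*(1)$ takes values in $E$. Fix a complex conjugation $c\in\Gamma_{F^+}$ and write $\gamma^c=c\gamma c$. For $\gamma\in\Gamma_L$ define a bilinear form on $\CS\times\CS^*$ by
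\begin{equation}\label{eq: beta}
\beta_\gamma(x,x^*)=\langle x(\gamma),x^*(\gamma)\rangle-\langle x(\gamma^c),x^*(\gamma^c)\rangle .
\end{equation}

\begin{prop}\label{prop: pairing}
There are $t\geq2$ and $\gamma_1,\dots,\gamma_t\in\Gamma_L$ such that, for each $i$, some linear combination of the forms $\beta_{\gamma_j}$ with $1\le j\le t$, $j\neq i$, is a perfect pairing.
\end{prop}
\begin{proof}
It suffices to show that the span of all $\beta_\gamma$ contains a perfect pairing, since we can then list each $\gamma$ that is needed twice.

We use the following remark. Let $W_1,\dots,W_4$ be pairwise non-isomorphic absolutely irreducible representations of $\Gamma=\Gamma_F$ or $\Gamma_{F^+}$ that are trivial on $\Gamma_L$. Let $\CS_j\subset\Hom_\Gamma(\Gamma_L,W_j)$ be finite-dimensional subspaces. Then the image of $\Gamma_L$ spans $\mathbf{W}=\bigoplus_j\Hom(\CS_j,W_j)$. Indeed, its span is a subrepresentation that is killed by no non-zero equivariant map $\mathbf W\to W_j$. In both cases below, $\gamma\mapsto\beta_\gamma$ comes from a quadratic map on $\mathbf W$. The image of $\Gamma_L$ is a subgroup, so by polarization the span of the $\beta_\gamma$ contains all values of this quadratic map.

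Suppose first that $V^c\not\simeq V$. Take $\Gamma=\Gamma_F$ and the representations $V$, $V^c$, $V^*(1)$, $V^*(1)^c$; the last two differ in weight from the first two. By Lemma \ref{lemma: elements}(3) we may take for the $\CS_j$ the spaces $\CS$, $\CS^*$ and their conjugates. The span of the $\beta_\gamma$ then contains all forms of rank one, hence all forms. We conclude by Lemma \ref{lemma: local}.

Suppose now that $V^c\simeq V$. Then $\Pi$ descends to $F^+$, and $N$ is even because the $l_{v,j}$ are non-zero and symmetric about $0$. The representation $V$ has two extensions $V^\pm$ to $\Gamma_{F^+}$, and every complex conjugation has trace zero on them by \cite{CLH}. We have $\CS=\CS^+\oplus\CS^-$ with $\CS^\pm=H^1_f(F^+,V^\pm)$, and likewise for $\CS^*$. Formula \eqref{eq: euler} over $F^+$ gives $\dim\CS^\pm=\dim\CS^{*\pm}$. Since $c$ changes the sign of the pairing,
$$\beta_\gamma(x,x^*)=2\langle x^+(\gamma),x^{*+}(\gamma)\rangle+2\langle x^-(\gamma),x^{*-}(\gamma)\rangle .$$
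Apply the remark to $\Gamma_{F^+}$ and $V^\pm$, $(V^\pm)^*(1)$. The span of the $\beta_\gamma$ contains every sum of a form on $\CS^+\times\CS^{*+}$ and a form on $\CS^-\times\CS^{*-}$, so it contains a perfect pairing.
\end{proof}

\section{Theta Lifts and Stickelberger Elements}\label{sec-theta}

Here we realize the representations $r_\chi$ on $H$ by theta lifting and show that they satisfy congruences modulo $L$-values. The result is Theorem \ref{thm: congruence}. Its constants must not depend on the primes at which $\chi$ is ramified.

\subsection{The basic theta lift}
Let $G=\RU(Y)$, and let $\omega$ be the Weil representation of $G(\BA)\times H(\BA)$ attached to $\psi$ and the splitting characters $(\mu^m,\mu^N)$. Let $\Theta$ be the theta functional on $\omega$. At a place that splits as $ww^c$, we use $w$ to identify the two groups with $\GL_N(F_w)$ and $\GL_m(F_w)$. The local Weil representation then acts on Schwartz functions on $\Mat_{m\times N}(F_w)$ by
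\begin{equation}\label{eq: split model}
\omega(g,h)\phi(x)=(\mu\abs{\cdot}^{\frac12})(\det g)^m\,(\mu\abs{\cdot}^{\frac12})(\det h)^N\,\phi({}^thxg).
\end{equation}
We write $x'$ for the first $N$ rows of $x$ and $x''$ for the last $d$ rows.

The representation $\Pi\otimes\mu^m$ is regular algebraic, conjugate self-dual and cuspidal. So it is a simple generic parameter for $G$, and every member of its packet occurs in the discrete spectrum with multiplicity one \cite{Mok,KMSW,CZ}. Let $\pi$ be the member that is spherical for the self-dual lattices at the inert places and belongs to the holomorphic discrete series at infinity. It is cuspidal, because its archimedean component is tempered.

All local theta lifts $\sigma_v$ of $\pi_v$ to $H$ are non-zero. At $v\mid\infty$, with the signature of $Y$ oriented according to $\psi$, this follows from \cite{KV}. The highest weight of $\sigma_v$, up to the shift caused by $\mu^N$, has the entries $\frac12(l_{v,j}-m-1)+j$ for $l_{v,j}>0$, then $d$ zeros, then $\frac12(l_{v,j}-m-1)+j+d$ for $l_{v,j}<0$. Condition \eqref{eq: gap} says exactly that this weight is integral and dominant. At inert places $\sigma_v$ is spherical. At split places $\sigma_v=(\Pi_w\times1_d)\otimes\mu_w^N$, where $\times$ denotes normalized induction and $1_d$ is the trivial representation of $\GL_d$ \cite{Mi}.

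For $f\in\pi$ and $\phi\in\omega$ put
$$\theta(\phi,f)(h)=\int_{G(F^+)\backslash G(\BA)}\Theta(\omega(g,h)\phi)\overline{f(g)}\,dg .$$
Since $X$ is anisotropic, the Rallis inner product formula holds in its convergent form \cite{Li,Ich,GQT}. For factorizable data it says that the square norm of $\theta(\phi,f)$ is a fixed non-zero constant times the Euler product of the integrals
\begin{equation}\label{eq: local zeta}
Z_v=\int_{G(F^+_v)}\langle\omega(g)\phi_v,\phi_v\rangle\overline{\langle\pi_v(g)f_v,f_v\rangle}\,dg ,
\end{equation}
the product being defined by continuation of the $L$-function. The integrals converge absolutely, because $\pi_v$ is tempered. For spherical unit vectors, $Z_v$ is the local factor of $L(s_0,\Pi)$ times a non-zero number that does not depend on $\Pi$. At a split place with residue field of order $q$, this number is $\prod_{j=1}^N(1-q^{-d-j})$.

No $Z_v$ vanishes identically. At infinity this holds because $\pi_v$ is square-integrable and occurs discretely in $\omega_v$. At a split place, take for $\phi_v$ the characteristic function of the set where $x'$ lies in a small open subgroup and $x''$ is integral. Since $s_0\geq1$, we have $L^S(s_0,\Pi)\neq0$ by \cite{JS}. So the global theta lift of $\pi$ is non-zero, and it is isomorphic to $\otimes_v\sigma_v$.

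\begin{lemma}\label{lemma: vector at l}
There is a non-zero vector in $\sigma_\fl$ on which the subgroup $\GL_N(\CO_\fl)$ of $H'$ acts by $\eta_0\circ\det$.
\end{lemma}
\begin{proof}
The functions in $\Pi_\fl\times1_d$ supported on the open cell form the $\GL_N(\CO_\fl)$-module $C_c^\infty(\Mat_{d\times N}(F_\fl))\otimes\Pi_\fl$. The first factor contains the smooth functions on primitive row vectors. This is the module induced from the trivial character of the stabilizer $P$ of $(0,\dots,0,1)$ in $\GL_N(\CO_\fl)$. So it suffices to find a non-zero vector in $\Pi_\fl$ on which $P$ acts by $\eta_0\circ\det$. The new vector \cite{JPSS} of the twist of $\Pi_\fl$ by an extension of $\eta_0^{-1}$ is such a vector.
\end{proof}

Choose non-zero vectors $e_v\in\sigma_v$ for $v\in S$, which are Iwahori-fixed above $p$ and given by Lemma \ref{lemma: vector at l} at $\fl$. Let $K=\prod_vK_v$ be an open compact subgroup of $H(\BA^\infty)$ fixing them. We take $K_v$ to be the Iwahori subgroup above $p$, torsion-free at $\fl$, and the stabilizer of the standard lattice outside $S$. Let $\xi$ be the dual of $\otimes_{v\mid\infty}\sigma_v$, with a fixed orthonormal basis. We regard automorphic forms as functions $\varphi:H(\BA^\infty)\to\xi$ with $\varphi(\gamma h)=\xi(\gamma)\varphi(h)$ for $\gamma\in H(F^+)$. By weak approximation, a $K_S$-invariant form is determined by its values on $H(\BA^{S\infty})$.

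Fix factorizable $f$ and $\phi$ that are spherical outside $S$ and have local lift $e_v$ at $v\in S$. At infinity we take for $\phi_\infty$ an $H_\infty$-invariant element of the tensor product of the Fock space with $\xi$, chosen so that the $\xi$-valued form
$$\theta_0:=\theta(\phi,f)$$
is non-zero.

\subsection{Good primes and test vectors}
Choose $h_0\in H(\BA^{S\infty})$, with almost all components equal to $1$, such that $\theta_0(h_0)\neq0$. The function $\varphi_0(h')=\theta_0(h'h_0)$ is a non-zero automorphic form on $H'$. It lies in a finite-dimensional space $M'$ of forms of fixed level on which $\GL_N(\CO_\fl)$ acts by $\eta_0\circ\det$. Choose a linear form $\ell_0$ on $M'$ with $\ell_0(\varphi_0)\neq0$ that is an eigenvector for the spherical Hecke operators. Its eigenvalues are those of an automorphic representation $\sigma'$ of $H'(\BA)$.

Let $r'$ be the Galois representation attached to $\bc(\sigma')\otimes\mu^{-N}\abs{\cdot}^{1/2}$, and let $\bar r'$ be its semisimplified reduction. The inertia group at $\fl$ acts on $r'$ by the scalar character $\eta_0$. Fix an element $\tau$ of this inertia group, of profinite order prime to $p$, such that $\bar r'(\tau)$ is a scalar different from $1$.

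For a prime $\fq\nmid p$ of $F$ we write $\Phi_\fq$ for a Frobenius element, and $\Sigma_\fq$ for an element of the corresponding inertia group whose tame character is the fixed generator of $\BZ_p(1)$.

\begin{defn}
A prime $\fq\notin S$ of $F$ is {\sl good} if it is split over $F^+$, the component of $h_0$ below $\fq$ is trivial, $\mathrm N\fq\equiv1\pmod p$, and $\bar r'(\Phi_\fq)=\bar r'(\tau)$.

A {\sl twisting datum} consists of a finite set $Q$ of good primes with $Q\cap Q^c=\emptyset$, a finite abelian $p$-group $\Delta$, and a continuous homomorphism $\bkappa:F^\times\backslash\BA_F^\times\to\Delta$ that is trivial at the places of $S$ and unramified outside $Q$.
\end{defn}

Given a twisting datum, put $\bchi=\bkappa/\bkappa^c$ and view it also as a character of $\Gamma_F$. For a character $\chi$ of $\Delta$ we denote $\chi\circ\bchi$ again by $\chi$. It is the base change of the restriction $\chi^\flat$ of $\chi\circ\bkappa$ to $\RU(1)(\BA)$. Define the {\sl Stickelberger element} $\CL_Q\in\Qb[\Delta]$ and an element $\fs_Q\in\BZ[\Delta]$ by
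\begin{equation}\label{eq: stick}
\chi(\CL_Q)=\frac{L^{S\cup Q\cup Q^c}(s_0,\Pi\otimes\chi)}{L^S(s_0,\Pi)},\qquad\fs_Q=\prod_{\fq\in Q}(\bchi(\Sigma_\fq)-1).
\end{equation}
We call $\chi$ {\sl primitive} if $\chi(\fs_Q)\neq0$, that is, if $\chi$ is ramified at every prime of $Q$.

Let $\phi_\chi$ be obtained from $\phi$ by replacing, for each $\fq\in Q$, the characteristic function of $\Mat_{m\times N}(\CO_\fq)$ by
\begin{equation}\label{eq: test}
\phi_{\chi,\fq}(x)=\chi_\fq(\det x')\,\mathbf 1_{\GL_N(\CO_\fq)}(x')\,\mathbf 1_{\Mat_{d\times N}(\CO_\fq)}(x'').
\end{equation}
We do this also when $\chi_\fq$ is unramified. Put $\pi_\chi=\pi\otimes(\chi^\flat\circ\det)$ and
$$\theta_\chi:=\theta\big(\phi_\chi,\,f\cdot(\chi^\flat\circ\det)\big).$$

Let $K_0(Q)\subset K$ be the subgroup of elements that are block upper triangular of type $(N,d)$ modulo each $\fq\in Q$. Applying $\chi_\fq$ to the determinant of the first block gives a character of $K_0(Q)$. Let $M_\chi$ be the space of $\xi$-valued forms that transform by this character. By \eqref{eq: split model}, $\theta_\chi\in M_\chi$. We equip $M_\chi$ with the Hermitian form
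$$[\varphi_1,\varphi_2]=\sum_{h\in H(F^+)\backslash H(\BA^\infty)/K_0(Q)}\langle\varphi_1(h),\varphi_2(h)\rangle .$$
All these double cosets have trivial stabilizer, because $K_\fl$ is torsion-free.

\begin{prop}\label{prop: rallis}
There is $C_0\neq0$, independent of the twisting datum, such that for every character $\chi$ of $\Delta$,
$$[\theta_\chi,\theta_\chi]=C_0\prod_{\fq\in Q}(\mathrm N\fq)^{Nd}\cdot\chi(\CL_Q).$$
\end{prop}
\begin{proof}
The integrals \eqref{eq: local zeta} at $S$ and at infinity do not depend on $\chi$. Let $\fq\in Q$ have norm $q$. The supports of $\phi_{\chi,\fq}$ and $\omega(g)\phi_{\chi,\fq}$ are disjoint unless $g\in\GL_N(\CO_\fq)$. For such $g$ the two occurrences of $\chi_\fq(\det g)$ cancel. Hence the integral at $\fq$ is $\prod_{j=1}^N(1-q^{-j})$. The Rallis formula now gives the result, because the contribution of $\fq$ to the index $[K:K_0(Q)]$ is
$$q^{Nd}\prod_{j=1}^N\frac{1-q^{-d-j}}{1-q^{-j}}.\qedhere$$
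\end{proof}

In particular $\theta_\chi\neq0$. It generates the theta lift $\sigma_\chi$ of $\pi_\chi$, and $r_{\sigma_\chi}\simeq r_\chi$.

\subsection{Integrality and primitivity}
Let $\BW$ be the symplectic space over $\BQ$ underlying $X\otimes_FY$, and let $\varrho$ denote the action of its Heisenberg group on $\omega$. In a Schr\"odinger model of $\omega^{p\infty}$, let $\omega^\circ$ be the module of $\Zb$-valued Schwartz functions. It is spanned by the Heisenberg translates of the characteristic function $\phi^\circ$ of a lattice. It is stable under $G(\BA^{p\infty})\times H(\BA^{p\infty})$ and under change of Schr\"odinger model. Indeed, these operators involve only roots of unity, powers of $\sqrt\ell$ for primes $\ell\neq p$, and values of $\mu$, all of which are $p$-adic units.

We take the maximal compact subgroup $K_\infty$ of $G_\infty$, and hence the Fock space, to be the one defined by an orthogonal $F$-basis of $Y$.

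\begin{lemma}\label{lemma: CM theta}
For a fixed Fock vector $\phi_\infty'$ and a fixed $\phi_p'\in\omega_p$, the numbers $\Theta(\phi'_\infty\otimes\phi'_p\otimes\phi')$ with $\phi'\in\omega^\circ$ form a bounded subset of $\Qb$.
\end{lemma}
\begin{proof}
Choose a lattice $\Omega\subset\BW$ on which the symplectic form is even and whose closure fixes $\phi'_p\otimes\phi^\circ$. It suffices to treat $\phi'=\varrho(x)\phi^\circ$ with $x\in\Omega\otimes\BZ_{(p)}$. The Fock space determines a complex structure on $\BW_\BR$, a positive Hermitian form $(\ ,\ )$, and a Gaussian $\phi_\infty^\circ$. The function
$$\vartheta_x(z)=e^{\pi(z,z)/2}\,\Theta\big(\varrho(z)\phi^\circ_\infty\otimes\phi_p'\otimes\varrho(x)\phi^\circ\big),\qquad z\in\BW_\BR,$$
is holomorphic. The number to be bounded is a fixed linear combination of its Taylor coefficients at $0$, say of order at most $j$. Since $\Theta$ is invariant under the rational Heisenberg group, $\vartheta_0$ is a section of the line bundle $\CN$ on $\mathcal A=\BW_\BR/\Omega$ attached to $(\ ,\ )$, and
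\begin{equation}\label{eq: translate}
\vartheta_x(z)=e^{\pi(z,x)-\pi(x,x)/2}\,\vartheta_0(z-x).
\end{equation}

The complex structure commutes with $F$ and preserves the $F$-lines given by the orthogonal bases of $X$ and $Y$. So the abelian variety $\mathcal A$ has complex multiplication, and it extends to an abelian scheme over $\Zb$. Extend $\CN$ to it in such a way that $\vartheta_0$ is an integral section.

Let $M$ be an integer prime to $p$ with $Mx\in\Omega$. By \eqref{eq: translate}, $\vartheta_x(Mz)$ is the transform of $[M]^*\vartheta_0$ by an element of finite order of the theta group of $[M]^*\CN$, lying over translation by $-x/M$. Any element of the theta group is a scalar multiple of an integral one, and for an element of finite order this scalar is a unit. Hence $\vartheta_x(Mz)$ is an integral section of $[M]^*\CN$. As $[M]$ is \'etale, it induces an automorphism of the $j$-th infinitesimal neighbourhood $\mathcal A_j$ of the zero section. Therefore the $j$-jet of $\vartheta_x$ lies in $H^0(\mathcal A_j,\CN)$. This is a finitely generated $\Zb$-module that does not depend on $x$.
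\end{proof}

\begin{prop}\label{prop: integral}
There is a constant $C$ such that the following hold for every twisting datum.
\begin{enumerate}
\item For $h\in H(\BA^{S\infty})$, each coordinate of $\theta_\chi(h)$ and of $\overline{\theta_\chi(h)}$ is given, as a function of $\chi$, by an element of $p^{-C}\Zb[\Delta]$.
\item $\CL_Q\in p^{-C}\Zb[\Delta]$.
\item For the trivial character $\chi=1$, some coordinate of some value of $\theta_1$ on $H(\BA^{S\infty})$ has valuation at most $C$. The same is true of $\overline{\theta_1}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Consider the coordinates of the function
$$g\mapsto\Theta(\omega(g,h)\phi_\chi)\,\chi^\flat(\det g)^{-1}.$$
By \eqref{eq: split model} and \eqref{eq: test} they are spherical at the primes of $Q$. Their level at $S$, their $K_\infty$-types and their infinitesimal character are fixed. So they lie in a finite-dimensional space of automorphic forms on $G$ that depends neither on $h$, nor on $\chi$, nor on the datum. By real approximation, forms in this space are determined by their values on $K_\infty G(\BA^\infty)$. Integration against $\bar f$ is therefore a fixed finite linear combination of evaluations at points $g_j$ of this set, and
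$$\theta_\chi(h)=\sum_jC_j\,\chi^\flat(\det g_j)^{-1}\,\Theta(\omega(g_j,h)\phi_\chi).$$
Now $\phi_\chi=\sum_{\delta\in\Delta}\chi(\delta)\phi_\delta$, where each $\phi_\delta$ agrees with $\phi$ outside $Q$ and is a characteristic function at $Q$. The components of $\omega(g_j,h)\phi_\delta$ at $p$ and $\infty$ depend only on $j$, and the remaining component lies in a fixed multiple of $\omega^\circ$. Lemma \ref{lemma: CM theta} gives the assertion for $\theta_\chi$. The same lemma for the complex conjugate Weil representation gives it for $\overline{\theta_\chi}$.

(2) This follows from (1) and Proposition \ref{prop: rallis}, since each double coset has a representative in $H(\BA^{S\infty})$.

(3) Let $\fq\in Q$ have norm $q$. Let $T_j$ be the spherical Hecke operator of $H'$ at $\fq$ attached to the diagonal matrix with $j$ entries $\varpi_\fq^{-1}$ and $N-j$ entries $1$. M\"obius inversion over the lattices between $\fq\CO_\fq^N$ and $\CO_\fq^N$ gives
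$$\phi_{1,\fq}=\sum_{j=0}^N(-1)^jq^{\frac{j(j-1)}2-\frac{jN}2}\mu(\varpi_\fq)^{jN}\,\omega(T_j)\mathbf 1_{\Mat_{m\times N}(\CO_\fq)}.$$
The eigenvalue of this combination of the $T_j$ on $\sigma'$ is
$$L\big(\tfrac12,(\sigma'_\fq\otimes\mu_\fq^{-N})^\vee\big)^{-1}=\det\big(1-q^{-1}r'(\Phi_\fq)^{-1}\big).$$
Its complex conjugate is $\det(1-r'(\Phi_\fq))$. Both are $p$-adic units, because $\fq$ is good. Thus the function $h'\mapsto\theta_1(h'h_0)$ lies in $M'$, and the value of $\ell_0$ on it has the same valuation as $\ell_0(\varphi_0)$. The complex conjugates of these two numbers also have equal valuations. Since $\ell_0$ is a fixed finite linear combination of coordinates of values at points of $H'(\BA^{S\infty})$, part (3) follows.
\end{proof}

\subsection{The congruence ideal}

\begin{lemma}\label{lemma: mult one}
Let $\chi$ be primitive and let $\sigma$ be an automorphic representation that contributes to $M_\chi$.
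\begin{enumerate}
\item For $\fq\in Q\cup Q^c$, the restriction of $r_\sigma$ to $\Gamma_{F_\fq}$ is $(\rho_1\otimes\chi)\oplus\rho_2$, with $\rho_1$ and $\rho_2$ unramified of dimensions $N$ and $d$.
\item If $r_\sigma\simeq r_\chi$, then $\sigma=\sigma_\chi$ as a space of automorphic forms, and its contribution to $M_\chi$ is isomorphic to $\otimes_{v\in S}\sigma_v^{K_v}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fq\in Q$. By \cite[Proposition 6.7]{MP}, the space of vectors in $\sigma_\fq$ transforming as required is isomorphic to the subspace of the Jacquet module of type $(N,d)$ on which $\GL_N(\CO_\fq)\times\GL_d(\CO_\fq)$ acts by $(\chi_\fq\circ\det)\otimes1$. This space is non-zero and $\chi_\fq$ is ramified. Hence $\sigma_\fq=(\tau_1\otimes\chi_\fq)\times\tau_2$, with $\tau_1$ and $\tau_2$ of unramified cuspidal support. The geometric lemma identifies the space with the spherical vectors of $\tau_1\otimes\tau_2$. So it is a line, and $\tau_1$ and $\tau_2$ are spherical. This proves (1) at $\fq$, and conjugate self-duality gives it at $\fq^c$.

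Suppose $r_\sigma\simeq r_\chi$. The compatibilities recalled in Subsection \ref{subsec-def} give $\sigma\simeq\sigma_\chi$, and it remains to prove multiplicity one. The lifts of $\sigma$ to the smaller members of the Witt tower of $Y$ vanish. Otherwise, at an unramified split place, $\sigma$ would have $d+2$ Satake parameters in geometric progression with ratio the order of the residue field, although $\Pi$ is tempered. All local lifts of $\sigma$ to $G$ are non-zero, and
$$L(z,\bc(\sigma)\otimes\mu^{-N})=L(z,\Pi\otimes\chi)\prod_{j=1}^d\zeta_F(z+s_0-j)$$
has a pole at $z=s_0$. Under these three conditions, Yamana's criterion \cite{Ya} says that the global lift of $\sigma$ to $G$ is non-zero and cuspidal. By multiplicity one for $G$ this lift is $\pi_\chi$. So $\sigma$ is not orthogonal to $\sigma_\chi$. This applies to every copy of $\sigma_\chi$ among the automorphic forms on $H$, so there is only one copy.
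\end{proof}

Let $\CP$ be the finite set consisting of
\begin{itemize}
\item the pairs $(\chi,r_\chi)$, for all characters $\chi$ of $\Delta$, which we call {\sl theta points}; and
\item the pairs $(\chi,r_\sigma)$, where $\chi$ is primitive, $\sigma$ contributes to $M_\chi$, and $r_\sigma$ has the same semisimplified reduction as $r_1$.
\end{itemize}
Representations are taken up to isomorphism. Let $\BT$ be the $\CO[\Delta]$-algebra of functions on $\CP$ generated by the coefficients of the characteristic polynomials of $r(g)$, for $g\in\Gamma_F$. It is finite over $\CO$. Restriction to the theta points defines a homomorphism $\lambda:\BT\to\CO[\Delta]$. The {\sl congruence ideal} is
$$\fc=\{\lambda(\mathsf t)\mid\mathsf t\in\BT\text{ vanishes outside the theta points}\}.$$

\begin{thm}\label{thm: congruence}
There is a constant $C'$ with the following property. For every twisting datum there is $y\in\Zb[\Delta]$, whose augmentation has valuation at most $C'$, such that
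$$y\,\fs_Q\,\fc\subset\CL_Q\cdot\Zb[\Delta].$$
\end{thm}
\begin{proof}
The representation $\xi$ is algebraic, so we can fix a $\Zb$-lattice $\xi^\circ$ in it that is stable under $\prod_{v\mid p}K_v$. Call a family $(\varphi_\chi)\in\prod_\chi M_\chi$ integral if its values at the points of $H(\BA^{S\infty})$ come from $\xi^\circ\otimes\Zb[\Delta]$. Hecke operators outside $S\cup Q\cup Q^c$ with coefficients in $\Zb[\Delta]$ preserve integrality.

Fix an element $\mathsf e$ of the Hecke algebra of $K_S$ that acts on $\otimes_{v\in S}\sigma_v^{K_v}$ as the orthogonal projection onto $\otimes_ve_v$. It preserves integrality up to a fixed power of $p$.

Let $\mathsf t\in\BT$ vanish outside the theta points. If we drop the condition on the reduction in the definition of $\CP$, we obtain a finite $\CO$-algebra of which $\BT$ is a direct factor. By the Chebotarev theorem, it is generated by characteristic polynomials of Frobenius elements at split primes. So there is an integral Hecke operator that acts on $M_\chi$, for every primitive $\chi$, by $\chi(\lambda(\mathsf t))$ on $\sigma_\chi$ and by zero on all other $\sigma$. We denote it again by $\mathsf t$. By Lemma \ref{lemma: mult one}(2), for primitive $\chi$ and $\varphi_\chi\in M_\chi$,
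\begin{equation}\label{eq: projector}
[\theta_\chi,\theta_\chi]\cdot\mathsf t\,\mathsf e\,\varphi_\chi=\chi(\lambda(\mathsf t))\,[\varphi_\chi,\theta_\chi]\,\theta_\chi .
\end{equation}
After multiplication by $\chi(\fs_Q)$ this identity holds for all $\chi$.

By Proposition \ref{prop: integral}(3), choose $h_1$ and a coordinate of $\overline{\theta_1(h_1)}$ of valuation at most $C$. Let $\varphi_\chi$ be supported on the double coset of $h_1$, with $\varphi_\chi(h_1)$ equal to the corresponding basis vector of $\xi$. This family is integral up to a fixed power of $p$, and $[\varphi_\chi,\theta_\chi]$ is the chosen coordinate of $\overline{\theta_\chi(h_1)}$. Next choose $h_2$ and a coordinate of $\theta_1(h_2)$ of valuation at most $C$, and take this coordinate of \eqref{eq: projector} at $h_2$. By Propositions \ref{prop: rallis} and \ref{prop: integral}(1), the theorem holds with $y$ equal to a fixed power of $p$ times the product of the two coordinates.
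\end{proof}

\section{Auxiliary Primes and Trivial Zeros}\label{sec-primes}

We now choose a sequence of twisting data and pass to the limit in the Stickelberger elements.

\subsection{Choice of the twisting data}
Let $L'$ be the compositum of $L$ and the field cut out by $\bar r'$. Replacing $\gamma'$ and the elements $\gamma_1,\dots,\gamma_t$ of Proposition \ref{prop: pairing} by powers, we may assume that they lie in the kernel of $\bar r'$. This multiplies each $\beta_{\gamma_i}$ by a non-zero integer. We then replace $\gamma_i$ by $\tau\gamma_i$ for $1\le i\le t$. This does not change $\beta_{\gamma_i}$, because $\tau\in\Gamma_L$ and Selmer classes are unramified at $\fl$ and $\fl^c$.

\begin{prop}\label{prop: primes}
There is a $\BQ$-basis $\mathbf a_1,\mathbf b_1,\dots,\mathbf a_t,\mathbf b_t\in\BZ^{2t}$ of $\BQ^{2t}$, in which all coordinates of the standard basis vectors $\mathbf e_j$ are non-zero, and for each $\nu\geq1$ there is a twisting datum with
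$$\Delta_\nu=(\BZ/p^\nu)^{2t},\qquad Q_\nu=\{\fq_1,\dots,\fq_t,\fq'_1,\dots,\fq'_{2t}\},$$
such that the following hold.
\begin{enumerate}
\item As $\nu\to\infty$, $\Phi_{\fq_i}$ tends to $\gamma_i$ in $\Gamma_F$.
\item As $\nu\to\infty$, $\eps(\Phi_{\fq'_j})$ tends to $1$, and the action of $\Phi_{\fq'_j}$ on $V$ tends to a matrix without the eigenvalue $1$.
\item $\bchi(\Phi_{\fq_i})=\mathbf a_i$, $\bchi(\Sigma_{\fq_i})=\mathbf b_i$ and $\bchi(\Sigma_{\fq'_j})=\mathbf e_j$.
\end{enumerate}
\end{prop}
\begin{proof}
By the Chebotarev theorem, choose good primes $\fq_i$, of distinct residue characteristics and with $\mathrm N\fq_i\equiv1\pmod{p^\nu}$, that satisfy (1). Let $S_\nu$ be the union of $S$ with the $\fq_i$ and the $\fq_i^c$. Let $U\subset U_\nu$ be the groups of $S$-units and $S_\nu$-units of $F$. Consider the Kummer map
$$\mathrm{ku}:\Gamma_{F(\mu_{p^\infty})}\to\Hom(U_\nu,\BZ_p).$$
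The inertia groups at $S_\nu\setminus S$ lie in $\Gamma_{L'}$, and their images generate $\Hom(U_\nu/U,\BZ_p)$. The image of $\Gamma_{L'}$ in $\Hom(U,\BZ_p)$ is open, by Lemma \ref{lemma: elements}(3). So there is a power $e$ of $p$, independent of $\nu$, such that $\mathrm{ku}(\Gamma_{L'})$ contains $e\Hom(U_\nu,\BZ_p)$. We may assume that $e$ kills the $p$-power roots of unity in $F$. Choose the basis $\mathbf a_i,\mathbf b_i$ in $e^2\BZ^{2t}$.

Let $\kappa_j:\prod_{w\in S_\nu}F_w^\times\to\BZ/p^\nu$ be trivial at all places except the $\fq_i$, and let it send $\Phi_{\fq_i}$ and $\Sigma_{\fq_i}$ to the $j$-th coordinates of $\mathbf a_i$ and $\mathbf b_i$. It is $e^2$ times a homomorphism. Hence its restriction to $U_\nu$ lifts to $e\Hom(U_\nu,\BZ_p)$. Since $\mathrm{ku}(\tau)=0$, each of $\pm\kappa_j|_{U_\nu}$ is the reduction of $\mathrm{ku}(g)$ for some $g\in\tau\gamma'^{\,e}\Gamma_{L'}$.

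Choose a good prime $\fq'_j$ of new residue characteristic with $\Phi_{\fq_j'}$ close to such a $g$. Then (2) holds by Lemma \ref{lemma: elements}(2). The character $\CO_{\fq'_j}^\times\to\BZ/p^\nu$ that sends $\Sigma_{\fq'_j}$ to $1$ is a power residue symbol. For the appropriate choice of sign, it therefore restricts to $-\kappa_j$ on $U_\nu$. Since $S$ generates the class group, this character and $\kappa_j$ combine to a character of the idele class group that is unramified at all other primes. We take it as the $j$-th component of $\bkappa$. As $\bkappa$ is trivial at $\fq_i^c$ and unramified at $\fq_j'^{\,c}$, we obtain (3).
\end{proof}

For $\fq\in Q_\nu$ we use $c\Phi_\fq c$ and $c\Sigma_\fq c$ in place of $\Phi_{\fq^c}$ and $\Sigma_{\fq^c}$ from now on. The values of $\bchi$ on them are inverse to those in (3). The tame character of $c\Sigma_\fq c$ is the inverse of the fixed generator.

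\subsection{The limit of the Stickelberger elements}
Fix a non-principal ultrafilter on the set of indices $\nu$. Limits, and the words ``almost all $\nu$'', refer to this ultrafilter. Let $E'$ be the quotient of the ring of bounded sequences in $\Qb$ by the ideal of sequences that tend to zero. It is a field containing $E$. Put
$$\Lambda=E[[T_1,\dots,T_{2t}]]\subset\Lambda'=E'[[T_1,\dots,T_{2t}]].$$

Take a sequence of elements of $\Qb[\Delta_\nu]$ with bounded coefficients. Write them as polynomials in $T_j=[\mathbf e_j]-1$ with bounded coefficients, and pass to the limit in each coefficient. This is well defined, because $(1+T_j)^{p^\nu}-1$ tends to zero. It gives a ring homomorphism to $\Lambda'$, which sends sequences in $\CO[\Delta_\nu]$ to $\CO[[T_1,\dots,T_{2t}]]$. The limits
$$u_i=[\mathbf a_i]-1,\qquad z_i=[\mathbf b_i]-1\qquad(1\leq i\leq t)$$
form another system of coordinates of $\Lambda$. The limit of $\fs_{Q_\nu}$ is $\fs=\prod_iz_i\prod_jT_j$. By Proposition \ref{prop: integral}(2), the elements $\CL_{Q_\nu}$ have a limit $\CL\in\Lambda'$.

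\begin{prop}\label{prop: zeros}
\begin{enumerate}
\item For each $i$, $\CL$ lies in the ideal $(u_i^{2N},z_i)$.
\item Modulo $(z_1,\dots,z_t)$, $\CL$ is a unit multiple of $\prod_iu_i^{2N}$.
\item $\CL$ is coprime to $\fs$.
\end{enumerate}
\end{prop}
\begin{proof}
Dividing $\Delta_\nu$ by $\mathbf b_i$ and removing $\fq_i$ from $Q_\nu$ gives another twisting datum. Its Stickelberger element is bounded, by Proposition \ref{prop: integral}(2). By \eqref{eq: stick}, the image of $\CL_{Q_\nu}$ is the product of this element with
$$\prod_{\fq\in\{\fq_i,\fq_i^c\}}\det\big(1-\bchi(\Phi_\fq)\Phi_\fq\mid V(d)\big).$$
The elements $\gamma_i$ and $\gamma_i^c$ act trivially on $V(d)$. So this factor tends to $(-u_i)^N(1-(1+u_i)^{-1})^N$, which is a unit multiple of $u_i^{2N}$. This proves (1).

Now remove all the $\fq_i$ in the same way. The augmentation of the remaining Stickelberger element is the product of $\det(1-\Phi_\fq\mid V(d))$ over the $\fq'_j$ and their conjugates. It has a non-zero limit by Proposition \ref{prop: primes}(2) and $V^c\simeq V^*(1-d)$. This proves (2).

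The elements $z_i$ and $T_j$ are prime in $\Lambda'$. By (2), no $z_i$ divides $\CL$. Modulo $(z_1,\dots,z_t)$, the linear term of $T_j$ involves all of $u_1,\dots,u_t$, and $t\geq2$. So (2) also shows that $T_j$ does not divide $\CL$.
\end{proof}

\section{Congruences and Extension Classes}\label{sec-ext}

The aim of this section is to construct a $\Lambda$-module $\overline B$ carrying a cocycle, such that $\CL$ divides its Fitting ideal. The Hecke algebras $\BT_\nu$ of our twisting data may have unbounded rank. We therefore work in their ultraproduct without completing it, so that finitely many identities in the limit are exact identities for almost all $\nu$.

\subsection{A generalized matrix algebra}
Let $\widetilde\CP_\nu$ be the set of triples $(\chi,r,\alpha)$, where $(\chi,r)\in\CP_\nu$ and $\alpha=(\alpha_1,\dots,\alpha_m)$ is an ordering of the eigenvalues of $r(\gamma_0)$. Let $\CK_\nu$ be the ring of $\Qb$-valued functions on $\widetilde\CP_\nu$. Let $A_\nu\subset\CK_\nu$ be the subring generated by $\BT_\nu$ and the functions $\alpha_a$. At each point choose a basis for $r$, in which $r(\gamma_0)=\mathrm{diag}(\alpha)$ whenever the $\alpha_a$ are distinct. We obtain a representation $\Gamma_F\to\GL_m(\CK_\nu)$. Let $R_\nu$ be the $A_\nu$-span of its image.

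Fix an eigenbasis of $V$ for $\gamma_0$. A {\sl standard point} is a theta point with the ordering given by this basis followed by $1,\eps^{-1},\dots,\eps^{1-d}$. Its eigenvalues are distinct, by Lemma \ref{lemma: elements}(1). Restriction to the standard points extends $\lambda$ to $\lambda_\nu:A_\nu\to\CO[\Delta_\nu]$. We write
$$o=N+1,\qquad J=\{N+2,\dots,m\},$$
so that $o$ is the index of the trivial character.

\begin{lemma}\label{lemma: bounded}
The $A_\nu$-module $R_\nu$ is generated by the images of boundedly many elements of $\Gamma_F$.
\end{lemma}
\begin{proof}
Let $F_1$ be the field cut out by the semisimplified reduction of $r_1$. The image of $\Gamma_{F_1}$ is a pro-$p$ group. It is unramified outside $S\cup Q_\nu\cup Q_\nu^c$, and its inertia groups above $Q_\nu\cup Q_\nu^c$ are cyclic. The field $F_1$ has only finitely many cyclic extensions of degree $p$ unramified outside $S$, so the Frattini quotient has bounded rank. Hence the image of $\Gamma_F$ has boundedly many topological generators.

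These generate $R_\nu$ as an $A_\nu$-algebra, because $R_\nu$ is finite over $\CO$. Every word in them satisfies a monic polynomial of degree $m$ over $A_\nu$, and $R_\nu$ satisfies the polynomial identities of $m\times m$ matrices. By Shirshov's theorem \cite[\S4.2]{Ro}, the words of bounded length span $R_\nu$.
\end{proof}

Let $\Gamma^*$, $A^*$, $\CK^*$, $R^*$ be the ultraproducts of the $\Gamma_F$, $A_\nu$, $\CK_\nu$, $R_\nu$. Taking limits gives a surjection $\Gamma^*\to\Gamma_F$, through which $\Gamma^*$ acts on $V$. It also gives a character $\bchi:\Gamma^*\to\Lambda^\times$ and a homomorphism $\lambda:A^*\to\Lambda$. The sequences $\Phi_\fq$ and $\Sigma_\fq$, for the $6t$ primes of $Q_\nu\cup Q_\nu^c$, are elements of $\Gamma^*$.

Let $\fx\subset A^*$ be the inverse image of the maximal ideal of $\Lambda$. Let $A\subset\CK$ and $R\subset\Mat_m(\CK)$ be the localizations at $\fx$. Then $A$ is local with residue field $E$, the map $\lambda$ extends to $A$, and we have a representation
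$$\mathbf r:\Gamma^*\to\GL_m(\CK)$$
with traces in $A$. By Lemma \ref{lemma: bounded}, $R$ is the $A$-span of its image and is a finitely generated $A$-module.

We say that a property holds {\sl near $\fx$} if there is $(a_\nu)\in A^*\setminus\fx$ such that, for almost all $\nu$, it holds at every point of $\widetilde\CP_\nu$ where $a_\nu\neq0$. Elements of $\CK$ are functions defined near $\fx$, and any finite set of identities in $\CK$ holds pointwise near $\fx$.

The differences $\alpha_a-\alpha_b$ are units of $A$. So the diagonal matrix units $E_{aa}$ are polynomials in $\mathbf r(\gamma_0)$, and as in \cite[Chapter 1]{BC},
$$R=\bigoplus_{a,b}B_{ab}E_{ab},\qquad B_{aa}=A,\qquad B_{ab}B_{bb'}\subset B_{ab'},$$
with finitely generated $A$-modules $B_{ab}\subset\CK$. A cyclic product of matrix entries of $\mathbf r$ is the trace of a product of group elements and idempotents. Hence $\lambda$ sends it to the same product formed for $(V\otimes\bchi)\oplus1\oplus\cdots\oplus\eps^{1-d}$. In particular
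\begin{equation}\label{eq: cycles}
B_{ab}B_{ba}\subset\ker\lambda\qquad\text{if }a\neq b\text{ and }\max(a,b)>N .
\end{equation}
Since $V$ is absolutely irreducible, $B_{1a}B_{a1}=A$ for $a\leq N$. After conjugating by a diagonal matrix, we may therefore assume that $B_{ab}=A$ for $a,b\leq N$, and that $\lambda$ carries the upper left $N\times N$ block of $\mathbf r$ to $V\otimes\bchi$. We put
$$B:=B_{1o}=\cdots=B_{No}.$$
By \eqref{eq: cycles}, the simple modules of $R/\fx R$ are $V,1,\eps^{-1},\dots,\eps^{1-d}$.

\begin{lemma}\label{lemma: modules}
Let $W$ be a finite-dimensional module over $R/\fx R$.
\begin{enumerate}
\item There is a $\Gamma^*$-stable $\CO$-lattice $W^\circ\subset W$. For each $j$, the action on $W^\circ/p^j$ is the limit of continuous actions of $\Gamma_F$ that come from $R_\nu$-module structures, defined for almost all $\nu$.
\item For $w\in S$, the action of the diagonally embedded group $\Gamma_{F_w}$ is continuous. It is semistable if $w\mid p$.
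\item If all $\Sigma_\fq$ act trivially, then the action of $\Gamma^*$ comes from a continuous representation of $\Gamma_F$ unramified outside $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of $A^*$ in $E$ is $\CO$, and $R^*$ is finitely generated over $A^*$. So $R^*$ preserves a lattice. By Lemma \ref{lemma: bounded}, $R^*\otimes_{A^*}\CO/p^j$ is the ultraproduct of the finite rings $R_\nu\otimes_{A_\nu}\CO/p^j$, which have bounded order. It is therefore isomorphic to almost all of them. This proves (1).

The group $\Gamma_{F_w}$ has only finitely many continuous actions on $W^\circ/p^j$. So its limit action coincides with the action at level $\nu$ for almost all $\nu$, and it is continuous. If $w\mid p$, then $R_\nu$ is a lattice in a semistable representation with Hodge--Tate weights in a fixed interval. Thus each $W^\circ/p^j$ is a quotient of such a lattice. By Liu's theorem \cite{Liu}, a representation with this property is semistable. This proves (2).

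In (3), the actions at level $\nu$ are unramified outside $S$ for almost all $\nu$. There are only finitely many such actions on $W^\circ/p^j$, and we conclude as before.
\end{proof}

By Lemma \ref{lemma: mult one}(1), the matrices $\mathbf r(\Phi_\fq)$ and $\mathbf r(\Sigma_\fq)$ commute, and all minors of size $N+1$ of $\mathbf r(\Sigma_\fq)-1$ vanish. Let $\delta_\fq\in A$ be the upper left minor of size $N$ of $\mathbf r(\Sigma_\fq)-1$, and let $\delta$ be the product of all the $\delta_\fq$. Then $\lambda(\delta)$ is a unit multiple of $\fs^{2N}$. Expanding the minors of size $N+1$ that contain the upper left block, we obtain
\begin{equation}\label{eq: inertia}
\delta\cdot(\mathbf r(\Sigma_\fq)-1)\in RE_{11}R .
\end{equation}

\begin{lemma}\label{lemma: soule}
For $a\in J$ we have $\delta B_{ao}\subset B_{a1}B$.
\end{lemma}
\begin{proof}
Let $\mathfrak I$ be the two-sided ideal of $R$ generated by $E_{11}$ and the elements $\mathbf r(\Sigma_\fq)-1$. By \eqref{eq: inertia}, $\delta\mathfrak I\subset RE_{11}R$. So it suffices to show that $B_{ao}E_{ao}\subset\mathfrak I$ for $a\in J$.

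Put $P=(R/(\mathfrak I+\fx R))E_{oo}$ and $P'=\bigoplus_{a\in J}E_{aa}P$. By Nakayama's lemma we must show that $P'=0$. By \eqref{eq: cycles}, $P'$ is a submodule. If it is non-zero, it has a simple quotient $\eps^{-j}$ with $j\geq1$. The corresponding quotient of $P$ is an extension of $1$ by $\eps^{-j}$. It is generated by its $E_{oo}$-component, so it does not split. By Lemma \ref{lemma: modules}, it gives a non-zero class in $H^1(\Gamma_{F,S},E(-j))$ that is semistable at $p$.

Now $H^1(F_w,E(-j))=0$ for $w\nmid p$, and $H^1_g(F_w,E(-j))=0$ for $w\mid p$ \cite[Example 3.9]{BK}. So the class is locally trivial everywhere. By Poitou--Tate duality this contradicts Soul\'e's theorem \cite{So} that $H^2(\Gamma_{F,S},\BQ_p(j+1))=0$ for $j\geq1$.
\end{proof}

\subsection{The annihilator of $B$}

\begin{prop}\label{prop: annihilator}
We have $\lambda(\Ann_AB)\subset\CL\Lambda'$.
\end{prop}
\begin{proof}
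Let $h\in\Ann_AB$. We claim that, near $\fx$, the function $h\delta$ is supported on the standard points. By Lemma \ref{lemma: soule}, $h\delta$ kills $B_{ao}$ for all $a\neq o$. By \eqref{eq: inertia}, it kills the $(o,o)$ entry of each $\mathbf r(\Sigma_\fq)-1$. By Lemma \ref{lemma: bounded}, these amount to finitely many identities. So near $\fx$, at any point $(\chi,r,\alpha)$ where $h\delta\neq0$, the $o$-th basis vector spans a $\Gamma_F$-stable line, and the character on this line is unramified outside $S$. We prove the claim in three steps.

{\sl Step 1: the character is trivial.} It is semistable at $p$ with bounded weights, and its conductor at the other primes of $S$ is bounded in terms of $K$. So it belongs to a finite set that does not depend on $\nu$. For each non-trivial member $\psi'$ of this set, choose $g\in\Gamma_F$ and a polynomial $P_0$ over $\CO$ with $P_0(\psi'(g))=0$ and $P_0(1)\neq0$. Then $P_0(\mathbf r(g)_{oo})$ is a unit of $A$. Hence $\psi'$ does not occur near $\fx$.

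{\sl Step 2: all the characters $\eps^{-j}$ occur.} We may assume that $r=r_\sigma$. In the notation of \eqref{eq: shape}, the trivial character occurs in some $\rho_i(-a)$. Comparing weights gives $d_i=d+2a$. Hence $\eps^{-j}$ occurs in the summand $\rho_i(-a-j)$ for $0\leq j\leq d-1$. So
\begin{equation}\label{eq: reducible}
r\simeq(\rho\otimes\chi)\oplus1\oplus\cdots\oplus\eps^{1-d}
\end{equation}
for a representation $\rho$ of dimension $N$.

{\sl Step 3: $\rho\simeq V$.} Let $\CP'_\nu\subset\CP_\nu$ be the set of all points of the form \eqref{eq: reducible}. At these points $\rho$ is unramified outside $S$, by Lemma \ref{lemma: mult one}(1). It is semistable at $p$ with the weights of $V$, it satisfies $\rho^c\simeq\rho^*(1-d)$, and it has the same semisimplified reduction as $V$. Such representations give points of a Noetherian pseudodeformation ring $R^{\mathrm{ps}}$, which does not depend on $\nu$. The tangent space of $R^{\mathrm{ps}}[1/p]$ at $V$ is $H^1_g(F^+,\mathrm{ad}\,V)$, and this equals $H^1_f(F^+,\mathrm{ad}\,V)$ because $\Pi$ is generic \cite[\S\S1--2]{NT}. Thorne \cite[Theorem A]{Th} proved that this group vanishes if $V$ is irreducible on $\Gamma_{F(\mu_{p^\infty})}$, which is the case here. Hence there is $f_V\in R^{\mathrm{ps}}$ that is non-zero at $V$ and zero at all other $\Qb$-points.

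The ring $R^{\mathrm{ps}}$ is topologically generated by coefficients of characteristic polynomials. So the function $f_V(\rho)$ on $\CP'_\nu$ is the restriction of an element of $\BT_\nu$. The image of this element under $\lambda_\nu$ is the constant $f_V(V)$. These elements therefore define a unit of $A$, and $\rho\simeq V$ near $\fx$.

Thus $h\delta$ is supported above the theta points, near $\fx$. The functions $\prod_{a\neq b}(\alpha_a-\lambda_\nu(\alpha_b))$ define a unit of $A$ that vanishes at every non-standard ordering of a theta point. The claim follows.

So some unit multiple of $h\delta$ is represented by a sequence $h_\nu\in A_\nu$ supported on the standard points. The sum of the translates of $h_\nu$ under all permutations of $\alpha$ is a symmetric polynomial in $\alpha$ over $\BT_\nu$, so it lies in $\BT_\nu$. It is supported on the theta points, and its image in $\CO[\Delta_\nu]$ is $\lambda_\nu(h_\nu)$. Hence $\lambda_\nu(h_\nu)$ belongs to the congruence ideal.

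Apply Theorem \ref{thm: congruence} and pass to the limit. The elements $y$ tend to a unit of $\Lambda'$, so $\CL$ divides $\fs^{2N+1}\lambda(h)$. We conclude by Proposition \ref{prop: zeros}(3).
\end{proof}

\subsection{The cocycle}
Let $\overline B$ be the quotient of $B\otimes_A\Lambda$ by the submodule generated by the images of $B_{1a}B_{ao}$, for $a\in J$. Define
$$\mathbf b:\Gamma^*\to V\otimes_E\overline B,\qquad\mathbf b(g)=(\mathbf r(g)_{ao})_{a\leq N}.$$
Matrix multiplication gives $\mathbf b(gg')=\bchi(g)\,g\,\mathbf b(g')+\mathbf b(g)$. The coordinates of the values of $\mathbf b$ generate $\overline B$.

\begin{cor}\label{cor: fitting}
We have $\Fitt_\Lambda(\overline B)\subset\CL\Lambda'$.
\end{cor}
\begin{proof}
By Lemma \ref{lemma: soule} and \eqref{eq: cycles}, $\delta B_{1a}B_{ao}\subset(\ker\lambda)B$ for $a\in J$. So $B\otimes_A\Lambda\to\overline B$ becomes an isomorphism after inverting $\fs$. Fitting ideals commute with base change, and $\Fitt_A(B)\subset\Ann_AB$. The corollary now follows from Propositions \ref{prop: annihilator} and \ref{prop: zeros}(3).
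\end{proof}

Let $I=\{\pm1,\dots,\pm t\}$. For $1\leq i\leq t$, write $\Phi_i,\Sigma_i\in\Gamma^*$ for the elements attached to $\fq_i$, and $\Phi_{-i},\Sigma_{-i}$ for those attached to $\fq_i^c$. Put $\gamma_{-i}=\gamma_i^c$. All these elements act trivially on $V$. Since $\mathbf r(\Phi_i)$ and $\mathbf r(\Sigma_i)$ commute,
\begin{equation}\label{eq: relation}
(\bchi(\Phi_i)-1)\,\mathbf b(\Sigma_i)=(\bchi(\Sigma_i)-1)\,\mathbf b(\Phi_i)\qquad(i\in I).
\end{equation}
For a class $x$ in the abstract group cohomology $H^1(\Gamma^*,V)$, the values $x(\Phi_i)$ and $x(\Sigma_i)$ are well defined. Put
$$\partial x=(x(\Sigma_i))_{i\in I}\in V^I .$$
We embed $\CS$ in $H^1(\Gamma^*,V)$ by inflation. For $x\in\CS$ we have $\partial x=0$ and $x(\Phi_i)=x(\gamma_i)$. Define a pairing between $V^I$ and $\CS^*$ by
\begin{equation}\label{eq: residue pairing}
\{(v_i),x^*\}=\sum_{i\in I}\mathrm{sgn}(i)\,\langle v_i,x^*(\gamma_i)\rangle .
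\end{equation}

\begin{prop}\label{prop: classes}
The map $\ell\mapsto[\ell\circ\mathbf b]$ identifies $\Hom_\Lambda(\overline B,E)$ with a subspace $\CH\subset H^1(\Gamma^*,V)$. For $x\in\CH$ the following hold.
\begin{enumerate}
\item If $\partial x=0$, then $x\in\CS$.
\item $\{\partial x,x^*\}=0$ for all $x^*\in\CS^*$.
\end{enumerate}
\end{prop}
\begin{proof}
The cocycle $x=\ell\circ\mathbf b$ vanishes at $\gamma_0$, and $\gamma_0-1$ is invertible on $V$. So if $x$ is a coboundary it is zero, and then $\ell=0$.

By \eqref{eq: cycles} and the definition of $\overline B$, the extension of $1$ by $V$ defined by $x$ is a module over $R/\fx R$. By Lemmas \ref{lemma: modules}(2) and \ref{lemma: local}, its restriction to $\Gamma_{F_w}$ lies in $H^1_f(F_w,V)$ for every $w\in S$.

Let $\fq$ be one of the $\fq'_j$ or their conjugates. The commutation of $\mathbf r(\Phi_\fq)$ and $\mathbf r(\Sigma_\fq)$ gives $(\Phi_\fq-1)x(\Sigma_\fq)=0$. By Proposition \ref{prop: primes}(2), $x(\Sigma_\fq)=0$. Part (1) now follows from Lemma \ref{lemma: modules}(3).

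For (2), scale $x$ and $x^*$ so that they take values in dual lattices $T$ and $T^*(1)$. Fix $j$. By Lemma \ref{lemma: modules}(1), the reduction of $x$ modulo $p^j$ is the limit of continuous cocycles $x_\nu:\Gamma_F\to T/p^j$. By global reciprocity, the local invariants of $x_\nu\cup x^*$ add up to zero. We compute them for almost all $\nu$.

At $w\in S$, the restriction of $x_\nu$ is the reduction of the restriction of $x$. The invariant vanishes, because the local groups $H^1_f$ are orthogonal. At primes outside $S$ other than the $\fq_i$ and $\fq_i^c$, both classes are unramified, and the invariant vanishes. At the prime with index $i\in I$, the local Galois group acts trivially on $T/p^j$ and on $\mu_{p^j}$, and $x^*$ is unramified. There the invariant is $\mathrm{sgn}(i)\langle x_\nu(\Sigma_i),x^*(\Phi_i)\rangle$, up to a sign independent of $i$. The factor $\mathrm{sgn}(i)$ is the tame character of $\Sigma_i$. Hence $\{\partial x,x^*\}\equiv0\pmod{p^j}$ for every $j$.
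\end{proof}

\section{Vanishing of Selmer Groups}\label{sec-final}

It remains to exhibit an element of $\Fitt_\Lambda(\overline B)$ and to compare its leading form with that of $\CL$. By the leading form of a non-zero power series we mean its homogeneous part of lowest degree in the variables $u_i,z_i$.

By Proposition \ref{prop: pairing}, no non-zero element of $\CS^*$ is orthogonal to $V^I$ under \eqref{eq: residue pairing}. So the orthogonal complement $(\CS^*)^\perp\subset V^I$ has dimension $2Nt-\dim\CS^*$. By Proposition \ref{prop: classes}, $\partial$ maps $\CH+\CS$ into $(\CS^*)^\perp$ with kernel $\CS$.

Let $\mathbf H$ be the direct sum of $\CH+\CS$ and a complement of its image in $(\CS^*)^\perp$. For $x$ in this complement, define $(x(\Sigma_i))_i=\partial x=x$ and $x(\Phi_i)=0$. We obtain an exact sequence
\begin{equation}\label{eq: exact}
0\longrightarrow\CS\longrightarrow\mathbf H\xrightarrow{\ \partial\ }(\CS^*)^\perp\longrightarrow0 .
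\end{equation}
By Lemma \ref{lemma: local}, $\dim\mathbf H=2Nt=\dim V^I$. Fix bases, and let $Z(u,z)$ be the determinant of the linear map
\begin{equation}\label{eq: Z}
\mathbf H\to V^I,\qquad x\mapsto\big(u_{\abs i}\,x(\Sigma_i)-z_{\abs i}\,x(\Phi_i)\big)_{i\in I}.
\end{equation}
The polynomial $Z$ is homogeneous of degree $2N$ in each pair $(u_i,z_i)$.

\begin{prop}\label{prop: Z}
The polynomial $Z$ is not divisible by any $z_i$; in particular it is non-zero. It is the leading form of an element $D\in\Fitt_\Lambda(\overline B)$.
\end{prop}
\begin{proof}
Fix $i$. By Proposition \ref{prop: pairing}, choose $c_1,\dots,c_t\in E$ with $c_i=0$ such that $\beta=\sum_jc_j\beta_{\gamma_j}$ is perfect. Substitute $u_j=1$ and $z_j=c_j\zeta$, where $\zeta$ is a variable. If $z_i$ divided $Z$, the map \eqref{eq: Z} would kill an element $x_0+x_1\zeta+\cdots$ of $\mathbf H[\zeta]$ with $x_0\neq0$. Then $\partial x_0=0$, so $x_0\in\CS$, and
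$$\partial x_1=\big(c_{\abs j}\,x_0(\gamma_j)\big)_{j\in I}.$$
By \eqref{eq: beta}, \eqref{eq: residue pairing} and \eqref{eq: exact}, we get $\beta(x_0,x^*)=\{\partial x_1,x^*\}=0$ for all $x^*\in\CS^*$. This contradicts the choice of $\beta$.

The inclusion $\CH\subset\mathbf H$ is dual to a surjection $\mathbf H^\vee\to\overline B\otimes_\Lambda E$. By Nakayama's lemma it lifts to a surjection $\mathbf H^\vee\otimes\Lambda\to\overline B$. Lift $\mathbf b(\Sigma_i)$ and $\mathbf b(\Phi_i)$ to $V\otimes\mathbf H^\vee\otimes\Lambda$. We can choose the lifts so that their constant terms are the linear maps $x\mapsto x(\Sigma_i)$ and $x\mapsto x(\Phi_i)$.

The equations \eqref{eq: relation} then give $2Nt$ relations among the $2Nt$ generators of $\overline B$. Modulo terms of degree two,
$$\bchi(\Phi_i)-1\equiv\mathrm{sgn}(i)\,u_{\abs i},\qquad\bchi(\Sigma_i)-1\equiv\mathrm{sgn}(i)\,z_{\abs i}.$$
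So the matrix of these relations has no constant term, and its linear term is \eqref{eq: Z} up to the signs of the rows. Up to sign, its determinant is the required element $D$.
\end{proof}

\begin{thm}\label{thm: leading}
The leading form of $\CL$ is a non-zero constant multiple of $Z$. As a consequence, $\CS=\CS^*=0$.
\end{thm}
\begin{proof}
By Corollary \ref{cor: fitting} and Proposition \ref{prop: Z}, $\CL$ divides $D$. So the leading form $\CL_0$ of $\CL$ divides $Z$. A divisor of a multihomogeneous polynomial is multihomogeneous. Thus $\CL_0$ is homogeneous of some degree $N_i\leq2N$ in the pair $(u_i,z_i)$.

Since $z_i$ does not divide $Z$, the restriction of $\CL_0$ to $z_i=0$ is non-zero. By Proposition \ref{prop: zeros}(1), this restriction is divisible by $u_i^{2N}$. Hence $N_i=2N$ for all $i$, and $\CL_0$ is a constant multiple of $Z$.

In particular $\CL_0$ has total degree $2Nt$. By Proposition \ref{prop: zeros}(2), the monomial $\prod_iu_i^{2N}$ occurs in $\CL_0$, and so it occurs in $Z$. Its coefficient in $Z$ is the determinant of $\partial:\mathbf H\to V^I$. Therefore $\partial$ is bijective, and \eqref{eq: exact} gives $\CS=\CS^*=0$.
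\end{proof}

By the reductions of Subsection \ref{subsec-red}, this proves Theorem \ref{thm-main}. We end with its consequences for the cyclotomic tower.

\begin{proof}[Proof of Corollary \ref{cor-main}]
The hypotheses are preserved by base change to the CM fields $k(\mu_{2p^j})$, $j\geq1$. So Theorem \ref{thm-main} holds over all of them. We may replace $k$ by $k(\mu_{2p})$, so that $k$ is totally imaginary and $\Gamma=\Gal(k(\mu_{p^\infty})/k)$ is isomorphic to $\BZ_p$. Assertions (1) and (2) and the Panchishkin condition do not depend on the critical point $s$. We take $s<\frac12$ and write $V=V_s$.

(1) The weight argument of Lemma \ref{lemma: local} and local duality give $H^2(k_v,V)=0$ for all $v$. By Poitou--Tate duality, $H^2(\Gamma_{k,S},V)$ is then dual to a subspace of $H^1_f(k,V^*(1))$, so it is zero. The $\Gamma$-coinvariants of the finitely generated Iwasawa module in (1) are $H^2(\Gamma_{k,S},T)$. This group is finite, so the module is torsion.

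(2) and (3). Let $\mathcal C$ be the Selmer complex \cite{Ne} of the cyclotomic deformation of $V$, with the local conditions $V_v^+$ at $v\mid p$ and no condition at the other places of $S$. It is a perfect complex over the principal ideal domain $\CO[[\Gamma]][1/p]$. Its fibre at a character $\kappa$ of $\Gamma$ is the Selmer complex of $V\otimes\kappa$.

No finite place splits completely in the tower. So, outside a finite set of $\kappa$, the twists by $\kappa$ of $V$, $V_v^+$ and $V/V_v^+$, and their Tate duals, have no local invariants at the places of $S$. Suppose that $\kappa$ lies outside this set and that $V\otimes\kappa$ is a twist of finite order of some $V_{s'}$ with $s'$ critical. Then the local complexes at the places of $S$ not above $p$ are acyclic, and $H^1(k_v,V_v^+\otimes\kappa)=H^1_f(k_v,V\otimes\kappa)$ for $v\mid p$. Hence the cohomology of the fibre consists of $H^1_f(k,V\otimes\kappa)$ in degree one and the dual of $H^1_f(k,(V\otimes\kappa)^*(1))$ in degree two.

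Take such a $\kappa$ of finite order. By Theorem \ref{thm-main} over the field cut out by $\kappa$, the fibre at $\kappa$ is acyclic. So the cohomology of $\mathcal C$ is torsion. The corank of Greenberg's Selmer group is the rank of $H^1(\mathcal C)$, which proves (2). It also follows that all but finitely many fibres of $\mathcal C$ are acyclic. Applied to the twists of $V_{1/2}$, this proves (3).
\end{proof}

\end{document}
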